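\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Hypothesis}[Lemma]{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\rmO}{\mathcal{O}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rre}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\old}{\mathrm{old}}
\newcommand{\new}{\mathrm{new}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Spinodal decomposition spreads at the linear speed\\ in the Cahn-Hilliard equation}
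\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the invasion of a spinodally unstable state in the Cahn-Hilliard equation on the line. For mean concentrations $|m|\le 1/6$, which include the symmetric mixture, we prove that every nonzero compactly supported disturbance, of any size, spreads at the linear spreading speed in the sense of arrival times. For an open and dense set of disturbances we locate the front at all large times up to a bounded error, including its logarithmic delay. For these we also identify the wavenumber and frequency of the leading edge and show that phase separation persists throughout the wake. The upper bound rests on a weighted exponential entropy of the displaced mass, whose growth rate is exactly the linear one. The lower bounds use a frequency function and a Liouville argument. No assumption is made on the existence or stability of fronts.
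\end{abstract}

\section{Introduction and main results}

\subsection{Motivation}

The Cahn-Hilliard equation
\begin{equation}\label{e:CH0}
U_t=-(U_{xx}+U-U^3)_{xx},\qquad x\in\R,
\end{equation}
describes how a binary mixture demixes after a quench \cite{CH}. A uniform state $U\equiv m$ is unstable when $|m|<1/\sqrt3$. If it is disturbed in a bounded region only, phase separation starts there and advances behind two fronts. The marginal stability conjecture \cite{DL,vS} predicts that these fronts are \emph{pulled}: their speed, and the wavenumber and frequency of their leading edge, are those of the linearization at $U\equiv m$. Simulations support the predicted speed; see \cite{vS,S17} and the review \cite{AHS}.

The same speed organizes pattern formation behind a moving trigger. Goh and Scheel \cite{GS} showed that a long, moving, unstable plateau undergoes a Hopf bifurcation when its speed is close to the linear spreading speed, and that the bifurcation is supercritical for a saturating cubic nonlinearity. This suggests, at small amplitude, that the nonlinearity does not accelerate the instability. Scheel \cite{S17} constructed large-amplitude, time-periodic fronts that travel at the linear speed. Neither result says how fast a localized disturbance actually spreads. To our knowledge, the predicted speed has not been established for \eqref{e:CH0} as either an upper or a lower bound. We prove both.

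\subsection{Our setting}

Let $\varsigma=1-3m^2$ and write $U=m+\varsigma^{1/2}u(\varsigma^{1/2}x,\varsigma^2t)$. Then
\begin{equation}\label{e:CH}
u_t=-(u_{xx}+u-N(u))_{xx},\qquad N(u)=\gamma u^2+u^3,\qquad \gamma=3m\,\varsigma^{-1/2}.
\end{equation}
The linearization has the solutions $\re^{\nu x+P(\nu)t}$ with $P(\nu)=-\nu^4-\nu^2$, and
\begin{equation}\label{e:disp}
\rre P(-\mu+\ri k)=\Lambda(\mu)-(k^2-k_\mu^2)^2,\qquad \Lambda(\mu)=\tfrac14+2\mu^2+8\mu^4,\qquad k_\mu^2=\tfrac12+3\mu^2.
\end{equation}
The \emph{linear spreading speed} is $c=\min_{\mu>0}\Lambda(\mu)/\mu$. We denote the unique minimizer by $\eta$ and set $\kappa=k_\eta$. Explicitly \cite{vS,S17,GS},
\[
c=\frac{2(2+\sqrt7)\sqrt{\sqrt7-1}}{3\sqrt6}=1.622\ldots,\qquad \eta^2=\frac{\sqrt7-1}{24},\qquad \kappa^2=\frac{\sqrt7+3}{8}.
\]
The associated frequency in the co-moving frame is $\omega=8\eta\kappa^3$. In the variables of \eqref{e:CH0}, the speed is $c\,\varsigma^{3/2}$.

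Initial data $u_0$ are taken from the space $\mX$ of compactly supported functions in $H^1(\R)$, with norm
\[
\|u_0\|_\mX=\|(1+\re^{\eta x})u_0\|_{H^1}+\int(1+|x|\re^{\eta x})|u_0|\,dx.
\]
The position of the right front at level $\delta>0$ is
\[
X_\delta(t)=\sup\{x:|u(x,t)|\ge\delta\}.
\]
Statements about the left front follow by reflection.

\subsection{Summary of contributions}

\paragraph{An entropy with the linear growth rate.}
Collet and Eckmann \cite{CE} proved that the linear speed is an upper bound in the Swift-Hohenberg equation. There the term $-u^3$ is dissipative in every weighted $L^2$-norm. In \eqref{e:CH} the nonlinearity transports mass, and this sign is lost. In terms of the displaced mass $w=-\int_x^\infty u$, the natural quantity $\int\re^{ax}w^2$ has the quartic dissipation term $\int \re^{ax}(w_x^4+aww_x^3)$. This is negative when $w$ is close to a multiple of $\re^{-ax/4}$ on a long interval. We show that
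\[
\int\re^{2\eta(x-ct)}\big(\cosh(\beta w)-1\big)\,dx,\qquad \beta^2=3/2,
\]
is nevertheless nonincreasing along all solutions. The computation is an integration by parts in the tradition of entropy estimates for fourth-order equations \cite{BF,JM}. Weighted entropies were used to locate fronts of second-order equations in \cite{AHR}.

\paragraph{A lower bound for all disturbances.}
Without positivity, one must exclude that the nonlinearity cancels the growing modes. We first show that such a cancellation would force the solution to vanish on a half-line. We then show that the Agmon-Nirenberg frequency \cite{AN} of the weighted solution increases for as long as the front stays small, and that this cannot last.

\paragraph{Position and shape of the leading edge.}
The logarithmic delay of pulled fronts goes back to Bramson \cite{Br}. It reflects an effective Dirichlet condition at the front \cite{EvS,HNRR}, and it was predicted for pattern-forming fronts in \cite{SSES}. Without a comparison principle, Avery and Scheel \cite{AS} proved it for an open set of data near a spectrally stable front with constant wake. Avery, Carter and de Rijk \cite{ACR} proved the selection of pushed pattern-forming fronts, again near a stable front. These methods do not apply directly to \eqref{e:CH0}, whose periodic patterns are all unstable and coarsen. We use the entropy in place of spectral stability, so that no description of the wake is needed.

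\subsection{Hypothesis and main results}

We assume the following throughout.

\begin{Hypothesis}\label{h:m}
The mean concentration satisfies $|m|\le1/6$, that is, $\gamma^2\le3/11$.
\end{Hypothesis}

\begin{Theorem}[Spreading speed]\label{t:1}
There is $\delta_0>0$, depending only on $m$, such that the following holds for every nonzero $u_0\in\mX$ and every $0<\delta\le\delta_0$.
\begin{enumerate}
\item For each $0<\eps\le1$,
\[
\lim_{T\to\infty}\ \frac1T\sup_{(1-\eps)T\le t\le T}X_\delta(t)=c.
\]
In particular, the front first reaches the position $x$ at time $x/c+o(x)$.
\item The function $X_\delta(t)-ct+\frac{3}{2\eta}\log t$ is bounded above for $t\ge1$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Front position, leading edge and wake]\label{t:2}
There is a continuous map $\alpha:\mX\to\C$, nonzero on an open and dense set, with the following properties. Suppose that $\alpha=\alpha(u_0)\ne0$ and put
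\[
X_*(t)=ct-\frac{3}{2\eta}\log t+\frac1\eta\log|\alpha|.
\]
\begin{enumerate}
\item For $0<\delta\le\delta_0$ and all large $t$, we have $X_*(t)\le X_\delta(t)\le X_*(t)+C_\delta$.
\item For each $r_0>0$, all large $t$, and $x=X_*(t)+r$ with $0\le r\le r_0$,
\[
\big|\re^{\eta r}u(x,t)-r\cos\big(\kappa(x-ct)+\omega t+\arg\alpha\big)\big|\le C\log(2+r).
\]
\item For $0\le c_1<c_2\le c$ and all large $t$, the set $\{x\in[c_1t,c_2t]:|u(x,t)|\ge\delta_0\}$ has measure at least $\delta_0(c_2-c_1)t$.
\end{enumerate}
The positive constants $\delta_0$, $C$ and $C_\delta$ do not depend on $u_0$.
\end{Theorem}

Section \ref{s:pre} contains the entropy inequality and the pointwise bounds that follow from it. Theorem \ref{t:1}(i) is proved in Section \ref{s:speed}. Theorem \ref{t:1}(ii) and Theorem \ref{t:2} are proved in Section \ref{s:log}, which is independent of Section \ref{s:speed}. Section \ref{s:dis} describes what remains open.

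\section{Preliminaries and the entropy inequality}\label{s:pre}

Constants $C$ are independent of the solution, while constants $C_u$ may depend on it. We write $\|\cdot\|$ for the norm in $L^2(\R)$.

We first recall some standard facts. Equation \eqref{e:CH} is locally well posed in $H^1$, and solutions are smooth for $t>0$. With
\[
w=-\int_x^\infty u\,dx',\qquad \psi=-u_{xx}-u+N(u),\qquad \mE=\tfrac12u_x^2-\tfrac12u^2+\tfrac\gamma3u^3+\tfrac14u^4,
\]
we have $w_x=u$, $w_t=\psi_x$, and
\begin{equation}\label{e:energy}
\frac{d}{dt}\int\mE=-\|\psi_x\|^2,\qquad \frac12\frac{d}{dt}\|u\|^2\le-\|u_{xx}\|^2+\big(1+\tfrac{\gamma^2}{3}\big)\|u_x\|^2.
\end{equation}
Hence solutions are global. We may then read \eqref{e:CH} as a linear equation with the bounded coefficient $N(u)/u$. Duhamel's formula shows that $\|\re^{\mu x}u\|_{H^1}$ is controlled on bounded time intervals by its initial value, for every $\mu\in\R$ and uniformly for bounded $\|u_0\|_{H^1}$. For $t>0$, all derivatives of $u$ decay faster than any exponential. This justifies the integrations by parts below. Finally, the contraction argument for local existence also works in the norm $\sup_t\int\re^{t|k|}|\hat u(k,t)|\,dk$. Thus $u(\cdot,t)$ is real analytic for small $t>0$.

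\subsection{The entropy}

For $\beta>0$, define the following functions of $w$:
\[
h=\cosh\beta w,\qquad G=\frac{h-1}{\beta^2},\qquad g=G'=\frac{\sinh\beta w}{\beta},\qquad \theta=\frac gh,\qquad \tau=\frac Gh.
\]
They satisfy $g'=h$, $h'=\beta^2g$, $|\theta|\le1/\beta$, and $\theta^2=2\tau-\beta^2\tau^2$. For $a>0$, set
\[
\la\phi\ra=\int\re^{a(x-ct)}h(w)\,\phi\,dx,\qquad V_a=\la\tau\ra=\int\re^{a(x-ct)}G(w)\,dx,\qquad D_a=\la\tau^2+u^4\ra,
\]
and let $\sigma(a)=2\Lambda(a/2)-ac$. Note that $\sigma\ge0$ has a double zero at $a=2\eta$.

\begin{Proposition}\label{p:ent}
Let $\beta^2=3/2$. There is $s_0\in(0,\eta/4]$ such that, for $2\eta-s_0\le a\le2\eta$ and all $u_0\in\mX$,
\begin{equation}\label{e:ent}
V_a'+\tfrac1{30}D_a\le\sigma(a)V_a.
\end{equation}
In particular, $V_{2\eta}$ is nonincreasing.
\end{Proposition}

\begin{proof}
Put $\rho=\re^{a(x-ct)}$, $b=\frac12+a^2$, and $\ell=u_x+au+b\theta$.

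\textbf{Step 1:} An identity for all $a$ and $\beta$. Since $w_t=-u_{xxx}-u_x+N(u)_x$,
\begin{align*}
-V_a'-acV_a&=\int(\rho g)_{xx}u_x+\rho gu_x+(\rho g)_xN(u)\\
&=\big\la u_x^2+2auu_x+(a^2+1)\theta u_x+\beta^2\theta u^2u_x+(a\theta+u)N(u)\big\ra.
\end{align*}
The first three terms in the bracket equal
\[
\ell^2-a^2(u^2+\theta u_x)-2ab\,\theta u-b^2\theta^2.
\]
Integration by parts gives
\[
\la\theta u\ra=-aV_a,\qquad \la u^2+\theta u_x\ra=a^2V_a,\qquad \la\theta u^2u_x\ra=-\tfrac13\la(a\theta+u)u^3\ra.
\]
Moreover $\la\theta^2\ra=2V_a-\beta^2\la\tau^2\ra$ and $a^4-2a^2b+2b^2=2\Lambda(a/2)$. Therefore
\begin{equation}\label{e:id}
\sigma(a)V_a-V_a'=\big\la\ell^2+\beta^2b^2\tau^2+\big(1-\tfrac{\beta^2}3\big)(a\theta u^3+u^4)\big\ra+\gamma\la a\theta u^2+u^3\ra.
\end{equation}

\textbf{Step 2:} Removing the cubic term. Let $\Phi(w)=\int_0^wh\theta^2$. We integrate the $x$-derivatives of $\rho hu^3$, $\rho gu^2$, $\rho Gu$ and $\rho\Phi$, and substitute $u_x=\ell-au-b\theta$. This gives
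\begin{align*}
\la2au^3+3b\theta u^2\ra&=\la3u^2\ell+\beta^2\theta u^4\ra,& \la u^3-a\theta u^2-2b\theta^2u\ra&=-2\la\theta u\ell\ra,\\
\la\theta u^2\ra&=\la b\tau\theta-\tau\ell\ra,&\la\theta^2u\ra&=-a\textstyle\int\rho\,\Phi.
\end{align*}
We add these four identities with the weights $z_1$, $z_2$, $z_3$ and $2bz_2$, where
\[
z_1=\frac{2a}{9b-2a^2},\qquad z_2=1-2az_1,\qquad z_3=\tfrac43az_2.
\]
Since $3bz_1-az_2+z_3=a$, the result is
\begin{equation}\label{e:cubic}
\la a\theta u^2+u^3\ra=\la\ell\,\Pi+z_1\beta^2\theta u^4\ra-2abz_2\int\rho\big(\Phi-\tfrac23G\theta\big),\qquad \Pi=3z_1u^2-z_3\tau-2z_2\theta u.
\end{equation}
The function $\Phi-\frac23G\theta$ is odd in $w$. For $w>0$, using $(h-1)(h+2)^2\le(h+1)^3$, we have
\[
0\le\big(\Phi-\tfrac23G\theta\big)'=\frac{(h-1)^2(h+2)}{3\beta^2h^2}\le\frac{(h^2-1)^{3/2}}{3\beta^2h^2}=\frac\beta3(h\tau^2)'.
\]
Hence $|\Phi-\frac23G\theta|\le\frac\beta3h\tau^2$.

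\textbf{Step 3:} Positivity. We take $\beta^2=3/2$ and insert \eqref{e:cubic} into \eqref{e:id}. By Hypothesis \ref{h:m} and $\theta^2\le2\tau$,
\[
\ell^2+\gamma\ell\Pi\ge-\tfrac3{44}\Pi^2,\qquad \Pi^2\le6(3z_1u^2-z_3\tau)^2+\tfrac{48}5z_2^2\tau u^2,\qquad |\theta u^3|\le\tfrac12u^4+\tau u^2.
\]
Thus $\sigma(a)V_a-V_a'\ge\la A_1\tau^2+A_2u^4-A_3\tau u^2\ra$, with the coefficients given below. At $a=2\eta$ we have
\[
a=0.5237\ldots,\quad b=0.7742\ldots,\quad z_1=0.1631\ldots,\quad z_2=0.8291\ldots,\quad z_3=0.5789\ldots,\quad |\gamma|\beta<0.64,
\]
and so
\begin{align*}
A_1&=\tfrac32b^2-\tfrac23|\gamma|\beta abz_2-\tfrac9{22}z_3^2>0.899-0.144-0.138>0.6,\\
A_2&=\tfrac12-\tfrac a4-|\gamma|\beta z_1-\tfrac{81}{22}z_1^2>0.5-0.131-0.105-0.099>0.16,\\
A_3&=\tfrac a2+\tfrac3{44}\big(\tfrac{48}5z_2^2-36z_1z_3\big)<0.262+0.219<0.5.
\end{align*}
These strict inequalities persist for $a$ near $2\eta$. The claim follows from
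\[
0.6\,\tau^2+0.16\,u^4-0.5\,\tau u^2=0.5\,(\tau-\tfrac12u^2)^2+0.1\,\tau^2+0.035\,u^4.\qedhere
\]
\end{proof}

\begin{Remark}
For $m=0$ and $\beta^2=3$, the right side of \eqref{e:id} is the sum of squares $\la\ell^2+3b^2\tau^2\ra$, for every $a>0$. We fix $\beta^2=3/2$ from now on, because we need the term $u^4$ in the dissipation.
\end{Remark}

\subsection{Pointwise bounds}

\begin{Lemma}\label{l:pw}
Let $2\eta-s_0\le a\le2\eta$, $0<\mu<a/2$, and $j\ge0$. There are $C$ and $n$ with the following property. If $t\ge1$, $Z\in\R$, and $V_a(t-1)\le\re^{aZ}$, then, with $r=x-ct-Z$,
\[
|\partial_x^jw(x,t)|\le C(1+|r|)^n\quad\text{for }r\le0,\qquad |\partial_x^jw(x,t)|\le C\re^{-\mu r}\quad\text{for }r\ge0.
\]
\end{Lemma}

\begin{proof}
Translate so that $ct+Z=0$. By \eqref{e:ent}, $\int\re^{ax}G(w)\le C$ at all times in $[t-1,t]$. We call a quantity attached to the interval $[x,x+1]$ \emph{tame} if it is bounded by $C(1+\max\{-x,0\})^n$ for some $C$ and $n$. Since $G$ grows exponentially, $\int_x^{x+1}w^4$ is tame.

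Let $\chi$ be a translate of a fixed cutoff function. We test the equation for $w$ with $\chi^4w$ and the equation for $u$ with $\chi^4u$. In the second case the nonlinear term equals
\[
-\int\chi^4N'(u)u_x^2+\int(\chi^4)''\big(\tfrac34u^4+\tfrac23\gamma u^3\big),
\]
and $N'\ge-\gamma^2/3$. Young's inequality gives
\begin{align*}
\frac d{dt}\int\chi^4w^2+\int\chi^4(u_x^2+u^4)&\le C\int_{\operatorname{supp}\chi}(1+w^4),\\
\frac d{dt}\int\chi^4u^2+\int\chi^4u_{xx}^2&\le C\int_{\operatorname{supp}\chi}(1+u_x^2+u^4).
\end{align*}
We integrate the first inequality in time, and then the second against a cutoff in time. This shows that the local norms of $u$ in $L^\infty_tL^2_x\cap L^2_tH^2_x\subset L^8_tL^\infty_x$ over $[t-\frac12,t]$ are tame. Hence so are those of $N(u)-u$ in $L^{8/3}_tL^\infty_x$.

Now apply Duhamel's formula to $u_t+u_{xxxx}=(N(u)-u)_{xx}$. For $0<t'\le1$, the kernel of $\partial_x^i\re^{-t'\partial_x^4}$ has norm $\rmO(t'^{-i/4})$ in $L^1$ with any polynomial weight. As $t'^{-1/2}\in L^{8/5}(0,1)$, the case $i=2$ shows that $|u|$ is tame on $[t-\frac14,t]$. The case $i=3$ then gains one derivative at a time, on shrinking time intervals. So all $\partial_x^jw(\cdot,t)$ are tame. For $x\ge0$, we interpolate these uniform bounds with $\|w\|_{L^2(x,x+1)}\le C\re^{-ax/2}$, which follows from $G\ge w^2/2$.
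\end{proof}

We apply the lemma with $a=2\eta$ to $u(x,t)$ and to $u(-x,t)$. For $t\ge1$ and $\mu<\eta$, we obtain
\begin{equation}\label{e:cone}
|\partial_x^ju|\le C_ut^n\quad\text{for }|x|\le ct,\qquad |\partial_x^ju|\le C_u\re^{-\mu(|x|-ct)}\quad\text{for }|x|\ge ct.
\end{equation}
In particular, $X_\delta(t)-ct$ is bounded above.

\section{Proof of the spreading speed}\label{s:speed}

In this section $u_0\ne0$, and we write $M_\mu(t)=\|\re^{\mu x}u(t)\|$.

\subsection{Growth of weighted norms}

\begin{Lemma}\label{l:growth}
For $0<\mu<\eta$, we have $t^{-1}\log M_\mu(t)\to c\mu$ as $t\to\infty$.
\end{Lemma}

\begin{proof}
Let $\Theta(\mu)=\limsup t^{-1}\log\|\re^{\mu x}u\|_{H^1}$. By \eqref{e:cone}, $\Theta(\mu)\le c\mu$ for $0<\mu<\eta$, and for all $\mu$
\begin{equation}\label{e:quad}
\|\re^{2\mu x}N(u)\|_{L^1\cap L^2}\le C_u(1+t)^n\|\re^{\mu x}u\|_{H^1}^2.
\end{equation}
Write $\nu=-\mu+\ri k$ and $\tilde u(\nu,t)=\int\re^{-\nu x}u\,dx$, and let $\tilde N$ be the same transform of $N(u)$. Then $\tilde u_t=P(\nu)\tilde u+\nu^2\tilde N$.

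Suppose that $\mu_*\ge\eta$ and that $\Theta(\mu)\le c\mu$ on $(0,\mu_*)$. By \eqref{e:quad}, the function
\[
A(\nu)=\lim_{t\to\infty}\re^{-tP(\nu)}\tilde u(\nu,t)=\tilde u_0(\nu)+\nu^2\int_0^\infty\re^{-tP(\nu)}\tilde N(\nu,t)\,dt
\]
is analytic on
\[
\Omega(\mu_*)=\{\nu:\ \eta<\mu<2\mu_*,\ k>0,\ \rre P(\nu)>c\mu\}.
\]
This set is connected, because by \eqref{e:disp} its slice at each $\mu$ is an interval containing $k_\mu$.

\textbf{Step 1:} $A$ does not vanish identically on $\Omega(\eta)$. Assume that it does. Then $A$ vanishes on $\Omega(\mu_*)$ for every $\mu_*$ as above. Let $\eta\le\mu<2\mu_*$, $\Gamma\ge c\mu$, and $0<\eps\le1$. For those $k$ with $\rre P(\nu)>\Gamma+\eps$, we have $|k|\le C(1+\mu)$ and
\[
\tilde u(\nu,t)=-\nu^2\int_t^\infty\re^{(t-t')P(\nu)}\tilde N(\nu,t')\,dt'.
\]
Negative $k$ are covered here by complex conjugation. For the remaining $k$ we use the forward Duhamel formula, together with
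\[
(1+|k|)\,|\nu|^2\,\re^{t\rre P(\nu)}\le C\big((1+\mu)^3+t^{-3/4}\big)\re^{(\Gamma+\eps)t}.
\]
Plancherel's theorem yields
\begin{equation}\label{e:dich}
\sup_{t\ge0}\re^{-(\Gamma+2\eps)t}\|\re^{\mu x}u\|_{H^1}\le\|\re^{\mu x}u_0\|_{H^1}+C_\eps(1+\mu)^3\sup_{t\ge0}\re^{-\Gamma t}\|\re^{\mu x}N(u)\|.
\end{equation}
With $\Gamma=c\mu+\eps$ and \eqref{e:quad}, this gives $\Theta(\mu)\le c\mu$ on $(0,2\mu_*)$. Starting from $\mu_*=\eta$ and doubling repeatedly, we find that \eqref{e:dich} holds for all $\mu\ge\eta$.

Let $\operatorname{supp}u_0\subset[-R,R]$, $\mu_j=2^j\eta$, $\Gamma_0=c\eta+1$, $\Gamma_{j+1}=2\Gamma_j+3$, and
\[
m_j=\re^{R\mu_j}+\sup_{t\ge0}\re^{-\Gamma_jt}\|\re^{\mu_jx}u\|_{H^1}.
\]
Then $m_0<\infty$. Using \eqref{e:quad} and \eqref{e:dich} with $\Gamma=2\Gamma_j+1$ and $\eps=1$, we get $m_{j+1}\le C_u8^jm_j^2$. Hence both $\log m_j$ and $\Gamma_j$ are $\rmO(2^j)$, so that $M_{\mu_j}(t)\le\re^{C_u\mu_j(1+t)}$ for all $j$. Letting $j\to\infty$ shows that $u(x,t)=0$ for $x>C_u(1+t)$. By analyticity, $u(\cdot,t)\equiv0$ for small $t>0$. This contradicts $u_0\ne0$.

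\textbf{Step 2:} Interpolation. Let $\mu'=\eta+\eps$ and $\mu''=\eta+2\eps$, with $\eps$ small. By Step 1 and the identity theorem, $A$ is nonzero at some point of $\Omega(\eta)$ with $\rre\nu=-\mu'$. Hence $\|\re^{\mu'x}u\|_{L^1}\ge\re^{c\mu't}$ for large $t$. The forward Duhamel formula and \eqref{e:quad} give $M_{\mu''}\le C_u\re^{\Lambda(\mu'')t}$.

For $0<\mu<\eta$, write $\mu'=\vartheta\mu+(1-\vartheta)\mu''$, so that $\vartheta\ge\eps/(2\eta)$. Splitting the integral at a point and optimizing over that point gives $\|\re^{\mu'x}u\|_{L^1}\le C_{\mu,\eps}M_\mu^\vartheta M_{\mu''}^{1-\vartheta}$. Therefore
\[
\vartheta\Big(\liminf_{t\to\infty}t^{-1}\log M_\mu-c\mu\Big)\ge-\big(\Lambda(\mu'')-c\mu''\big)\ge-C\eps^2.
\]
We divide by $\vartheta$ and let $\eps\to0$.
\end{proof}

\subsection{A small front cannot persist}

Lemma \ref{l:growth} still allows the amplitude near $x=ct$ to tend to zero subexponentially. We now exclude this.

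\begin{proof}[Proof of Theorem \ref{t:1}(i)]
In view of \eqref{e:cone}, it suffices to find $\delta_0\in(0,1]$ for which the following is impossible: for some $\eps\in(0,\frac13)$ and a sequence $T\to\infty$,
\begin{equation}\label{e:small}
|u(x,t)|\le\delta_0\qquad\text{for }x\ge(1-3\eps)cT,\quad (1-\eps)T\le t\le T.
\end{equation}
Assume \eqref{e:small}, with $T$ large. Set $x_T=(1-2\eps)cT$ and $\mT=[(1-\eps)T+1,T]$. We repeat the last Duhamel argument in the proof of Lemma \ref{l:pw}. By \eqref{e:cone} and the rapid decay of the kernels, the region excluded in \eqref{e:small} contributes $o(1)$ at points $x\ge x_T$. Thus
\begin{equation}\label{e:small2}
|\partial_x^ju|\le C\delta_0\qquad\text{for }x\ge x_T,\quad t\in\mT,\quad j\le3.
\end{equation}

Let $I=[\eta/3,2\eta/3]$. Since $\log M_\mu$ is convex in $\mu$, the convergence in Lemma \ref{l:growth} is uniform on $I$, and the $\mu$-derivatives converge as well. This has two consequences. First, there is $\eps_1>0$ such that, for every fixed $n$ and large $T$,
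\begin{equation}\label{e:negl}
T^n\re^{\mu x_T}\le\re^{-\eps_1T}M_\mu(t),\qquad \mu\in I,\quad t\in\mT.
\end{equation}
Second, the variance $L^2=\frac12\partial_\mu^2\log M_\mu$ of the probability density $\re^{2\mu x}u^2/M_\mu^2$ satisfies $\int_IL^2\,d\mu=o(t)$. We may therefore fix $\mu=\mu(T)\in I$ with
\begin{equation}\label{e:var}
\int_\mT L^2\,dt=o(T^2).
\end{equation}

\textbf{Step 1:} The frequency. The function $v=\re^{\mu x}u$ solves $v_t=P(\partial_x-\mu)v+F$, with $F=\re^{\mu x}N(u)_{xx}$. The symmetric part of $P(\partial_x-\mu)$ is $S=\Lambda(\mu)-(\partial_x^2+k_\mu^2)^2$, and it commutes with the antisymmetric part. Let
\[
\mN=\frac{(Sv,v)}{\|v\|^2},\qquad \Sigma=\frac{\|(S-\mN)v\|}{\|v\|}.
\]
Differentiating, we find
\begin{equation}\label{e:freq}
(\log M_\mu)'=\mN+\frac{(F,v)}{\|v\|^2},\qquad \mN'=2\Sigma^2+2\frac{((S-\mN)v,F)}{\|v\|^2}\ge\Sigma^2-\frac{\|F\|^2}{\|v\|^2}.
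\end{equation}
Fix $\eps_0>0$ such that $J=[c\mu-2\eps_0,c\mu+2\eps_0]$ lies in $(0,\Lambda(\mu))$ for every $\mu\in I$.

\textbf{Step 2:} Monotonicity. We claim that, if $\delta_0$ is small, $t\in\mT$ and $\mN(t)\in J$, then
\begin{equation}\label{e:mono}
\mN'\ge\frac1{C(1+L^2)}-\re^{-\eps_1T}.
\end{equation}
Since $0<\Lambda(\mu)-\mN<k_\mu^4$, the differential operator $S-\mN$ has four distinct, purely imaginary characteristic roots. We diagonalize the associated first-order system, and let $q(x)$ be the Euclidean length of $(v,v_x,v_{xx},v_{xxx})$ in the new coordinates. Uniformly in $\mu\in I$ and $\mN\in J$, the function $q$ is comparable to $\re^{\mu x}\sum_{j\le3}|\partial_x^ju|$, and $|q_x|\le C|(S-\mN)v|$. In particular,
\[
\|q_x\|\le C\Sigma\|v\|,\qquad \|q\|\le C(1+\Sigma)\|v\|.
\]
For $x\ge x_T$, estimate \eqref{e:small2} gives $\re^{-\mu x}q\le C\delta_0$ and $|F|\le C\re^{-\mu x}q^2$. An integration by parts gives the Hardy-type inequality
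\begin{align*}
\int_{x_T}^\infty\re^{-2\mu x}q^4&=\frac{\re^{-2\mu x_T}q(x_T)^4}{2\mu}+\frac2\mu\int_{x_T}^\infty\re^{-2\mu x}q^3q_x\\
&\le C\re^{2\mu x_T}+C\delta_0\Big(\int_{x_T}^\infty\re^{-2\mu x}q^4\Big)^{1/2}\|q_x\|.
\end{align*}
For $x\le x_T$ we use \eqref{e:cone}. With \eqref{e:negl}, we conclude that $\|F\|^2\le(C\delta_0^2\Sigma^2+\re^{-\eps_1T})\|v\|^2$. For small $\delta_0$, \eqref{e:freq} then gives $\mN'\ge\frac12\Sigma^2-\re^{-\eps_1T}$.

By Chebyshev's inequality, an interval of length $4L$ carries three quarters of $\|v\|^2$. Hence
\[
\|v\|^2\le CL\sup q^2\le CL\|q\|\,\|q_x\|\le CL(1+\Sigma)\Sigma\|v\|^2.
\]
This gives $\Sigma^2\ge1/(C(1+L^2))$ and proves \eqref{e:mono}.

\textbf{Step 3:} Conclusion. We have $(F,v)=(\re^{\mu x}N(u),(\partial_x+\mu)^2v)$. On $\mT$,
\[
\|\re^{\mu x}N(u)\|\le C\delta_0\|v\|,\qquad \|v\|_{H^2}^2\le C(1+\Lambda(\mu)-\mN)\|v\|^2.
\]
Hence $|(\log M_\mu)'-\mN|\le C\delta_0(1+|\mN-c\mu|)$. For small $\delta_0$, it follows that $|(\log M_\mu)'-c\mu|\ge\eps_0/2$ whenever $|\mN-c\mu|\ge\eps_0$. But $\log M_\mu-c\mu t=o(T)$ on $\mT$. So there are times $t_1$ in the first third of $\mT$ and $t_2$ in the last third at which $|\mN-c\mu|<\eps_0$.

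By \eqref{e:mono}, $\mN$ cannot decrease by $\eps_0$ while it stays in $J$. It therefore cannot leave $J$ downward after $t_1$, and if it left upward it could not return to its value at $t_2$. Thus $\mN\in J$ on $[t_1,t_2]$. Integrating \eqref{e:mono} and using the Cauchy-Schwarz inequality, we obtain
\[
2\eps_0\ge\frac{(t_2-t_1)^2}{C\int_\mT(1+L^2)\,dt}-T\re^{-\eps_1T}.
\]
By \eqref{e:var}, the right side tends to infinity, a contradiction. The conditions imposed on $\delta_0$ involve neither $u_0$ nor $\eps$.
\end{proof}

\section{The leading edge and the logarithmic delay}\label{s:log}

Until Section \ref{ss:wake}, we regard $u$ and $w$ as functions of $\xi=x-ct$ and $t$. We put
\[
v=\re^{\eta\xi}u,\qquad H=\re^{\eta\xi}N(u).
\]
By Duhamel's formula, $v=v^\old+v^\new$, where
\[
v^\old(t)=K_0(t)*v_0+\int_0^{t/2}K_2(t-t')*H(t')\,dt',\qquad v^\new(t)=\int_{t/2}^tK_2(t-t')*H(t')\,dt',
\]
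and
\[
K_j(\xi,t)=\frac1{2\pi}\int(\ri k-\eta)^j\re^{\ri k\xi+\lambda(k)t}\,dk,\qquad \lambda(k)=-(k^2-\kappa^2)^2+4\ri\eta k(3\kappa^2-k^2).
\]
Note that $\lambda(\kappa+l)=\ri\omega-dl^2+\rmO(l^3)$, with $d=4\kappa^2+12\ri\eta\kappa$.

We also need a damped form of \eqref{e:ent}. Let $a=2\eta-s$. Then $\sigma(a)\le Cs^2$. Since $G\le C(w^2+h\tau^2)$ and $\int\re^{a\xi}w^2\le4a^{-2}\int\re^{a\xi}u^2$, we have $V_a\le C(D_a+\int\re^{a\xi}u^2)$. After decreasing $s_0$, we obtain
\begin{equation}\label{e:damp}
V_a'+s^2V_a+\tfrac1{60}D_a\le Cs^2\int\re^{-s\xi}v^2\,d\xi,\qquad a=2\eta-s,\quad 0<s\le s_0,
\end{equation}
with $C$ independent of $s$. We measure the position of the front by
\[
Y(t)=a_0^{-1}\log V_{a_0}(t),\qquad a_0=2\eta-s_0.
\]
If $Y(t-1)\le Z+M$, then Lemma \ref{l:pw} with $\mu=3\eta/4$ gives
\begin{equation}\label{e:env}
|H(\xi,t)|+\mathbf 1_{\{\xi\le Z+2\}}|v(\xi,t)|\le C_M\,\re^{\eta Z}\re^{-\eta|\xi-Z|/2}.
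\end{equation}

\subsection{Reflection at the front}

Since $v$ is small behind the front, we can subtract its value at a mirror point, provided that this point has the same phase. For $r\ge0$, let $\varrho=\varrho(r)$ be a multiple of $\pi/\kappa$ nearest to $r$, so that $|r-\varrho|<2$. Define
\[
\Delta_{Z,r}\phi=\phi(Z+r)-\phi(Z+r-2\varrho).
\]
Let $\chi$ be a smooth even cutoff, supported in $[-\kappa/2,\kappa/2]$ and equal to one near zero. Define $K_j^+$ like $K_j$, with the additional factor $\chi(k-\kappa)$. For $j=0,2$,
\begin{equation}\label{e:rem}
|K_j-2\rre K_j^+|\le Ct^{-3/4}\re^{-t/C},\qquad |K_j^+|+t\,|(\partial_t-\ri\omega)K_j^+|\le C(1+t)^{-1/2}.
\end{equation}

\begin{Lemma}\label{l:ker}
Let $p_r(t)=\min\{t^{-3/4},\,t^{-1},\,(1+r)t^{-3/2}\}$. If $K$ is one of $K_j$, $K_j^+$, $t(\partial_t-\ri\omega)K_j^+$, with $j=0,2$, then
\[
|\Delta_{Z,r}K(\cdot-\zeta,t)|\le C(1+|\zeta-Z|)\,p_r(t).
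\]
\end{Lemma}

\begin{proof}
By \eqref{e:rem}, we only need to treat the last two kernels for $t\ge1$. Put $y=Z+r-\varrho-\zeta$ and $E(l)=\chi(l)(\ri\kappa+\ri l-\eta)^j\re^{(\lambda(\kappa+l)-\ri\omega)t}$. Since $\re^{2\ri\kappa\varrho}=1$,
\begin{equation}\label{e:sin}
\Delta_{Z,r}K_j^+(\cdot-\zeta,t)=\frac{\ri}{\pi}\,\re^{\ri\kappa(Z+r-\zeta)+\ri\omega t}\int E(l)\re^{\ri ly}\sin(l\varrho)\,dl.
\end{equation}
Only the odd part of $E(l)\re^{\ri ly}$ contributes. It is bounded by
\[
C(|l|+|l|^3t+|ly|)\re^{-l^2t}\le C(1+|y|)\,|l|\,\re^{-l^2t/2}.
\]
Now use $|\sin l\varrho|\le\min\{1,|l|\varrho\}$ and integrate. For the last kernel, $E$ carries the additional factor $t(-dl^2+\rmO(l^3))$, and the final bound on the odd part is unchanged.
\end{proof}

Put $f_Z(t)=\int(1+|\xi-Z|)\,|H(\xi,t)|\,d\xi$. The lemma gives
\begin{equation}\label{e:new}
|\Delta_{Z,r}v^\new(t)|\le C\int_0^{t/2}p_r(t')f_Z(t-t')\,dt',\qquad \int_0^\infty p_r\le C\log(2+r).
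\end{equation}
If $t\ge2$ and $Y\le Z+M$ on $[t/2-1,t]$, then \eqref{e:env} and \eqref{e:new} show that
\begin{equation}\label{e:edge}
|v(Z+r,t)-\Delta_{Z,r}v^\old(t)|\le C_M\,\re^{\eta Z}\log(2+r),\qquad r\ge0.
\end{equation}

\subsection{Fronts cannot sustain themselves}

The next proposition says that a front keeps its position only if it is fed by $v^\old$. It takes the place of a spectral stability assumption.

\begin{Proposition}\label{p:liou}
For every $M\ge0$ there is $\eps>0$ such that no solution satisfies both of the following conditions at a time $t_1\ge1/\eps$ with $Z=Y(t_1)>-\infty$:
\begin{itemize}
\item[(a)] $Y(t)\le Z+M$ for $t_1/8\le t\le t_1$;
\item[(b)] $|\Delta_{Z,r}v^\old(t)|\le\eps(1+r)\re^{\eta Z}$ for $r\ge0$ and $t_1/2\le t\le t_1$.
\end{itemize}
\end{Proposition}

\begin{proof}
Suppose that there are such solutions for a sequence $\eps\to0$. Constants in this proof may depend on $M$.

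\textbf{Step 1:} An ancient limit. We translate each solution so that $(Z,t_1)$ becomes $(0,0)$. This multiplies $v$ and $H$ by $\re^{-\eta Z}$ and gives $V_{a_0}(0)=1$. For $-t_1/2\le t\le0$, estimates \eqref{e:env}, \eqref{e:edge} and (b) give
\[
|v|\le C\re^{\eta\xi/2}\quad\text{for }\xi\le0,\qquad |v|\le C(1+\xi)\quad\text{for }\xi\ge0.
\]
For each fixed $a\in[a_0,2\eta)$, it follows that $V_a$ is bounded there, uniformly along the sequence. Indeed, we can use (a) on $\xi\le0$, and $|w|\le C(1+\xi)\re^{-\eta\xi}$ on $\xi\ge0$.

By Lemma \ref{l:pw}, a subsequence of the functions $w$ converges locally uniformly on $\R\times(-\infty,0]$, together with all derivatives. We use the same letters for the limit, and we write $f=f_0$ and $\Delta_r=\Delta_{0,r}$. By \eqref{e:new}, (b), and dominated convergence,
\begin{equation}\label{e:anc}
|\Delta_rv(t)|\le C\int_0^\infty p_r(t')f(t-t')\,dt',\qquad t\le0.
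\end{equation}

For $0<s\le s_0$ and $a=2\eta-s$, define
\[
W(t)^2=\int\re^{-s\xi}v^2\,d\xi,\qquad Q(t)^2=\int\re^{a\xi}u^4\,d\xi,\qquad [\phi]_s^2=\sup_{t\le0}\,s^2\int_{-\infty}^t\re^{-s^2(t-t')}\phi(t')^2\,dt'.
\]
Then $Q^2\le D_a$ and $[W]_s<\infty$. We integrate \eqref{e:damp} for the approximating solutions, starting from a fixed negative time. We pass to the limit along the sequence, using Fatou's lemma on the left and dominated convergence on the right. Then we send the starting time to $-\infty$. This gives
\begin{equation}\label{e:WQ}
\sup_{t\le0}V_a(t)+s^{-2}[Q]_s^2\le C[W]_s^2,
\end{equation}
with $C$ independent of $s$. For $s=s_0$, the same argument with the normalization $V_{a_0}(0)=1$ gives $1\le C[W]_{s_0}^2$. So the limit is not zero.

\textbf{Step 2:} The limit vanishes. Up to a null set, $r\mapsto r-2\varrho(r)\le r$ is an injective piecewise translation of $[0,\infty)$ into $(-\infty,2]$. Also $\int_{-\infty}^2\re^{-s\xi}v^2=\int_{-\infty}^2\re^{a\xi}u^2\le CQ$. Hence
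\[
W^2\le CQ+2\int_0^\infty\re^{-sr}|\Delta_rv|^2\,dr.
\]
The norm $[\,\cdot\,]_s$ does not increase under time delays. By \eqref{e:anc} and Minkowski's inequality, $[\Delta_rv]_s\le C\log(2+r)[f]_s$. Therefore
\begin{equation}\label{e:Wf}
[W]_s^2\le C[Q]_s+Cs^{-1}|\log s|^2[f]_s^2.
\end{equation}
By \eqref{e:env}, the region $|\xi|\ge4|\log s|/\eta$ contributes $\rmO(s)$ to $f$. On its complement, Lemma \ref{l:pw} gives $|H|\le C|\log s|^n\re^{a\xi/2}u^2$. So $f\le Cs+C|\log s|^{n+2}Q$ by the Cauchy-Schwarz inequality. We insert this and $[Q]_s\le Cs[W]_s$ into \eqref{e:Wf}, and obtain
\[
[W]_s^2\le Cs[W]_s+Cs|\log s|^2+Cs|\log s|^{2n+6}[W]_s^2.
\]
Thus $[W]_s\to0$ as $s\to0$. By \eqref{e:WQ} and Fatou's lemma, $w\equiv0$. This contradicts Step 1.
\end{proof}

\subsection{Asymptotics of the incoming wave}

We first prove a weaker delay, uniformly on bounded sets of data.

\begin{Lemma}\label{l:54}
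If $\|u_0\|_\mX\le R$, then for all $t\ge0$ we have $\re^{\eta Y(t)}\le C_R(1+t)^{-5/4}$ and
\begin{equation}\label{e:H}
|H(\xi,t)|\le C_R(1+t)^{-5/4}\re^{-\eta|\xi-Z_1(t)|/2},\qquad Z_1(t)=-\tfrac5{4\eta}\log(1+t).
\end{equation}
\end{Lemma}

\begin{proof}
For $t\le1$, the weighted $H^1$-bound gives $|u|\le C_R(1+\re^{\eta\xi})^{-1}$, and hence \eqref{e:H}. For $t\ge1$, \eqref{e:H} follows from the first claim and \eqref{e:env}.

Suppose that the first claim fails. Then there is a sequence of solutions and times $t_1$ such that $(1+t)^{5/4}\re^{\eta Y(t)}$ attains its maximum over $[0,t_1]$ at $t_1$, and such that this maximum $\mathcal M$ tends to infinity. Since $Y(t)\le C_R+Ct$ by \eqref{e:ent}, we have $t_1\to\infty$. Condition (a) of Proposition \ref{p:liou} holds with $\re^{\eta M}=8^{5/4}$.

Let $Z=Y(t_1)$. For $1\le t\le t_1$ we have $Y(t-1)\le Z'$, where $\re^{\eta Z'}=\mathcal Mt^{-5/4}$ and $|Z'-Z|\le C\log t_1$. So $f_Z(t)\le C\mathcal Mt^{-5/4}\log t_1$, by \eqref{e:env}. Moreover,
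\[
\int(1+|\xi-Z|)|v_0|\,d\xi+\int_0^1f_Z\,dt\le C_R(1+|Z|)\le C_R\,\mathcal M\log t_1.
\]
For $t_1/2\le t\le t_1$, Lemma \ref{l:ker} now gives
\[
|\Delta_{Z,r}v^\old(t)|\le C_R(1+r)\,t_1^{-3/2}\mathcal M\log t_1\le C_R(1+r)\,\re^{\eta Z}\,t_1^{-1/4}\log t_1.
\]
So (b) also holds eventually, which is impossible.
\end{proof}

Let a hat denote the Fourier transform in $\xi$. By \eqref{e:H}, the function
\[
B(k)=\hat v_0(k)+(\ri k-\eta)^2\int_0^\infty\re^{-\ri\omega t}\hat H(k,t)\,dt
\]
is smooth. We define
\begin{equation}\label{e:alpha}
\alpha(u_0)=\frac{\ri B'(\kappa)}{\sqrt\pi\,d^{3/2}}.
\end{equation}

\begin{Lemma}\label{l:old}
Fix a solution, and let $t\to\infty$ with $Z=\rmO(\log t)$. Then
\begin{align*}
t^{3/2}|\Delta_{Z,r}v^\old(t)|&\le(C|\alpha|+o(1))(1+r)&&\text{uniformly in }r\ge0,\\
t^{3/2}\Delta_{Z,r}v^\old(t)&=\varrho\,\rre\big(\alpha\,\re^{\ri\kappa(Z+r)+\ri\omega t}\big)+o(1)&&\text{locally uniformly in }r\ge0.
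\end{align*}
\end{Lemma}

\begin{proof}
Let
\[
v^+(t)=K_0^+(t)*v_0+\int_0^\infty\re^{-\ri\omega t'}K_2^+(t)*H(t')\,dt'=\frac1{2\pi}\int\chi(k-\kappa)B(k)\re^{\ri k\xi+\lambda(k)t}\,dk.
\]
Up to an exponentially small error, $v^\old-2\rre v^+$ is twice the real part of
\[
\int_0^{t/2}\big(K_2^+(t-t')-\re^{-\ri\omega t'}K_2^+(t)\big)*H(t')\,dt'-\int_{t/2}^\infty\re^{-\ri\omega t'}K_2^+(t)*H(t')\,dt'.
\]
The difference of kernels is an integral over $[t-t',t]$ of $(\partial_t-\ri\omega)K_2^+$ times a phase factor. By \eqref{e:rem}, Lemma \ref{l:ker} and \eqref{e:H},
\begin{equation}\label{e:plus}
|v^\new|+|v^\old-2\rre v^+|\le C_ut^{-3/4},\qquad |\Delta_{Z,r}(v^\old-2\rre v^+)|\le C_u(1+r)\,t^{-7/4}\log t.
\end{equation}
The first bound and the substitution $k=\kappa+l/\sqrt t$ show that, for $\xi=\rmO(\log t)$,
\[
\sqrt t\,v(\xi,t)=\rre\big((\pi d)^{-1/2}B(\kappa)\re^{\ri\kappa\xi+\ri\omega t}\big)+o(1).
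\]
On the other hand, $v=\rmO(t^{-5/4})$ for $\xi\le Z_1(t)$, by Lemma \ref{l:54} and \eqref{e:env}. Hence $B(\kappa)=0$. As in \eqref{e:sin}, it follows that
\[
\Delta_{Z,r}v^+=\frac\ri\pi\,\re^{\ri\kappa(Z+r)}\int\chi(l)\big(B'(\kappa)l+\rmO(l^2)\big)\re^{\lambda(\kappa+l)t+\ri l(Z+r-\varrho)}\sin(l\varrho)\,dl.
\]
The first claim follows from $|\sin l\varrho|\le|l|\varrho$ and \eqref{e:plus}. The second follows by dominated convergence after rescaling $l$, since $\int l^2\re^{-dl^2}dl=\frac12\sqrt\pi\,d^{-3/2}$.
\end{proof}

\subsection{Position of the front}

\begin{proof}[Proof of Theorem \ref{t:1}(ii)]
We show that
\begin{equation}\label{e:32}
\mathcal M:=\limsup_{t\to\infty}\,t^{3/2}\re^{\eta Y(t)}\le C|\alpha|.
\end{equation}
We may assume that $\mathcal M\in(0,\infty]$. Choose times $t_1\to\infty$ along which the upper limit is attained, and such that $t^{3/2}\re^{\eta Y(t)}\le2t_1^{3/2}\re^{\eta Y(t_1)}$ on $[t_1/8,t_1]$. If $\mathcal M=\infty$, we take times of running maxima. Condition (a) of Proposition \ref{p:liou} then holds with an absolute constant $M$. By the choice of $t_1$ and Lemma \ref{l:54}, $Y(t_1)=\rmO(\log t_1)$. By Lemma \ref{l:old}, condition (b) holds for large $t_1$ unless $\mathcal M\le C|\alpha|/\eps$. This proves \eqref{e:32}, and Lemma \ref{l:pw} turns it into the asserted bound on $X_\delta$.
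\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}, except for (iii)]
Let $\alpha\ne0$ and $Z=X_*(t)-ct$, so that $\re^{\eta Z}=|\alpha|t^{-3/2}$. By \eqref{e:32}, we have $Y\le Z+C$ on $[t/2-1,t]$ for large $t$. Since $\re^{\eta r}u(Z+r,t)=\re^{-\eta Z}v(Z+r,t)$, statement (ii) follows from \eqref{e:edge} and Lemma \ref{l:old}.

The upper bound in (i) follows from Lemma \ref{l:pw}. For the lower bound, choose $r_1$ such that $r\ge1+C\log(2+r)$ for $r\ge r_1$, with $C$ from (ii). The cosine in (ii) equals one at some $r\in[r_1,r_2]$, where $r_2=r_1+2\pi/\kappa$. So, for all large $t$,
\begin{equation}\label{e:active}
\max_{0\le r\le r_2}|u(Z+r,t)|\ge\re^{-\eta r_2}.
\end{equation}
This proves (i) if $\delta_0\le\re^{-\eta r_2}$.

It remains to study the map $\alpha$. Suppose that a sequence $u_0^n$ is bounded in $\mX$ and converges to $u_0\in\mX$ in $H^1$. Then the solutions converge pointwise. By \eqref{e:H} and dominated convergence, the contribution of $H$ to $B'(\kappa)$ converges as well. Since $\hat v_0'(\kappa)$ is continuous on $\mX$, so is $\alpha$.

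Now suppose that $\alpha(u_0)=0$. Take $\phi\in C_c^\infty(\R)$ with $\hat\phi(\kappa)\ne0$, let $x_n=2\pi n/\kappa$, and put
\[
u_0^n=u_0+\eps\,x_n^{-1}\re^{-\eta x}\phi(x-x_n).
\]
Then $\|u_0^n-u_0\|_\mX\le C\eps$ and $u_0^n\to u_0$ in $H^1$, while $\hat v_0'(\kappa)$ changes by $-\ri\eps\hat\phi(\kappa)+o(1)$. Thus $\alpha(u_0^n)\ne0$ for large $n$. Since $\eps>0$ is arbitrary, $\{\alpha\ne0\}$ is dense.
\end{proof}

\subsection{Phase separation in the wake}\label{ss:wake}

We return to the variable $x$. The front dissipates energy at a positive rate, and the energy flux is too weak to make up for this loss. Flux estimates of this kind go back to Gallay and Slijep\v{c}evi\'c \cite{GaS}.

\begin{proof}[Proof of Theorem \ref{t:2}(iii)]
The positive constants $e_i$ and $t_*$ below do not depend on $u_0$. Let $I_t=X_*(t)+[-1,r_2+1]$, with $t$ large. By Lemma \ref{l:pw}, $|u_x|\le C$ on $I_t$. So \eqref{e:active} gives $\int_{I_t}w(x,t)^2dx\ge4e_1$. The same lemma gives $\int_{I_t}w(x,t-t_*)^2dx\le e_1$ for a sufficiently large $t_*$. As $w_t=\psi_x$, it follows that $\int_{t-t_*}^t\int_{I_t}\psi_x^2\ge e_1/t_*$.

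Take $\phi_0\in C_c^\infty((c_1,c_2))$ with $0\le\phi_0\le1$, and let $\phi(x)=\phi_0(x/T)$. Summing over consecutive time intervals, we get
\begin{equation}\label{e:diss}
\int_0^T\!\!\int\phi\,\psi_x^2\ge e_2T\int\phi_0-o(T).
\end{equation}
The localized energy satisfies
\begin{equation}\label{e:flux}
\frac d{dt}\int\phi\,\mE=-\int\phi\,\psi_x^2-\int\big(\phi'\psi-(\phi'u_x)_x\big)\psi_x.
\end{equation}
By \eqref{e:cone}, $\int_{|x|\ge ct}u^2\le C_u$. Also $\mE\ge\frac12u_x^2+\frac18u^4-Cu^2$. So the first relation in \eqref{e:energy} gives, for $T\ge1$,
\[
\sup_{t\le T}\int(u_x^2+u^2+u^4)+\int_0^T\|\psi_x\|^2\le C_uT.
\]
Hence $\|u\|_{L^\infty}^3\le3\|u^2\|\,\|u_x\|\le C_uT$. Together with the second relation in \eqref{e:energy}, this yields $\int_0^T\!\int(\psi^2+u_{xx}^2+u_x^2)\le C_uT^{8/3}$. The time integral of the last term in \eqref{e:flux} is therefore $\rmO(T^{-1}T^{4/3}T^{1/2})=o(T)$.

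For large $T$, $\phi$ vanishes on the support of $u_0$. Since $\mE\ge-C\min\{u^2,1\}$, \eqref{e:diss} and \eqref{e:flux} give
\[
\int\phi\,\min\{u(x,T)^2,1\}\,dx\ge e_3T\int\phi_0-o(T).
\]
We choose $\phi_0$ with $\int\phi_0\ge(c_2-c_1)/2$ and decrease $\delta_0$ so that $e_3-\delta_0^2>2\delta_0$. The claim follows.
\end{proof}

\section{Discussion}\label{s:dis}

Hypothesis \ref{h:m} is used only in Step 3 of Proposition \ref{p:ent}, and we have not optimized the value $1/6$. Both theorems extend to every $m$ for which an inequality of the form \eqref{e:ent} holds. We do not know whether the front is pulled on the whole spinodal interval. Near its endpoints, simulations show frequencies and wavenumbers that differ from the linear prediction \cite{S17,AHS}.

On the closed, nowhere dense set $\{\alpha=0\}$, estimate \eqref{e:32} shows that the front falls arbitrarily far behind $ct-\frac3{2\eta}\log t$. For nonzero data in this set we have proved the lower bound on time windows, as in Theorem \ref{t:1}(i), but not at each single time.

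Theorem \ref{t:2} identifies the wavenumber and frequency in the leading edge. It does not show convergence to one of the periodic fronts of \cite{S17}, or that the pattern just behind the front has the predicted wavenumber $\omega/c$. Such a statement would require control of the coarsening process, which our method avoids.

Finally, the entropy is not restricted to small amplitudes. A version with a moving trigger could decide whether the supercritical bifurcation found in \cite{GS} is also the threshold for patterns of large amplitude.

\begin{thebibliography}{99}
\small
\bibitem{AN} S.~Agmon and L.~Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math., 20 (1967), pp.~207--229.

\bibitem{AHR} J.~An, C.~Henderson, and L.~Ryzhik, \emph{Pushed, pulled and pushmi-pullyu fronts of the Burgers-FKPP equation}, arXiv:2108.07861.

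\bibitem{ACR} M.~Avery, P.~Carter, and B.~de~Rijk, \emph{Selection of pushed pattern-forming fronts in the FitzHugh-Nagumo system}, arXiv:2603.24851.

\bibitem{AHS} M.~Avery, M.~Holzer, and A.~Scheel, \emph{Selection mechanisms in front invasion}, arXiv:2512.07764.

\bibitem{AS} M.~Avery and A.~Scheel, \emph{Universal selection of pulled fronts}, Comm. Amer. Math. Soc., 2 (2022), pp.~172--231.

\bibitem{BF} F.~Bernis and A.~Friedman, \emph{Higher order nonlinear degenerate parabolic equations}, J. Differential Equations, 83 (1990), pp.~179--206.

\bibitem{Br} M.~Bramson, \emph{Convergence of solutions of the Kolmogorov equation to travelling waves}, Mem. Amer. Math. Soc., 44 (1983).

\bibitem{CH} J.~W. Cahn and J.~E. Hilliard, \emph{Free energy of a nonuniform system. I. Interfacial free energy}, J. Chem. Phys., 28 (1958), pp.~258--267.

\bibitem{CE} P.~Collet and J.-P. Eckmann, \emph{Proof of the marginal stability bound for the Swift-Hohenberg equation and related equations}, arXiv:nlin/0005024.

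\bibitem{DL} G.~Dee and J.~S. Langer, \emph{Propagating pattern selection}, Phys. Rev. Lett., 50 (1983), pp.~383--386.

\bibitem{EvS} U.~Ebert and W.~van Saarloos, \emph{Front propagation into unstable states: universal algebraic convergence towards uniformly translating pulled fronts}, Phys. D, 146 (2000), pp.~1--99.

\bibitem{GaS} T.~Gallay and S.~Slijep\v{c}evi\'c, \emph{Energy flow in extended gradient partial differential equations}, J. Dynam. Differential Equations, 13 (2001), pp.~757--789.

\bibitem{GS} R.~Goh and A.~Scheel, \emph{Hopf bifurcation from fronts in the Cahn-Hilliard equation}, Arch. Ration. Mech. Anal., 217 (2015), pp.~1219--1263.

\bibitem{HNRR} F.~Hamel, J.~Nolen, J.-M. Roquejoffre, and L.~Ryzhik, \emph{A short proof of the logarithmic Bramson correction in Fisher-KPP equations}, Netw. Heterog. Media, 8 (2013), pp.~275--289.

\bibitem{JM} A.~J\"ungel and D.~Matthes, \emph{An algorithmic construction of entropies in higher-order nonlinear PDEs}, Nonlinearity, 19 (2006), pp.~633--659.

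\bibitem{S17} A.~Scheel, \emph{Spinodal decomposition and coarsening fronts in the Cahn-Hilliard equation}, J. Dynam. Differential Equations, 29 (2017), pp.~431--464.

\bibitem{SSES} C.~Storm, W.~Spruijt, U.~Ebert, and W.~van Saarloos, \emph{Universal algebraic relaxation of velocity and phase in pulled fronts generating periodic or chaotic states}, Phys. Rev. E, 61 (2000), pp.~R6063--R6066.

\bibitem{vS} W.~van Saarloos, \emph{Front propagation into unstable states}, Phys. Rep., 386 (2003), pp.~29--222.
\end{thebibliography}

\end{document}
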